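\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[letterpaper,margin=1.1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{asmp}[theorem]{Assumption}

\begin{document}

\begin{abstract}
We study the negative spectrum of $N$ particles in $\R^3$ with short range pair potentials when the essential spectrum is $[0,\infty)$. We prove that four particles always have finitely many bound states, whatever threshold obstructions their subsystems have. This disproves Gridnev's conjecture of a true four-body Efimov effect. For any $N\geq4$, the number of bound states is finite unless a proper subsystem of at least four particles has a zero energy resonance. This exception does occur: for every $N\geq5$ we construct a smooth, compactly supported pair potential for which $N$ identical bosons have infinitely many negative eigenvalues, while fewer bosons have no negative spectrum.
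\end{abstract}

\title[The $N$-body problem in three dimensions]{The $N$-body problem in three dimensions: Threshold obstructions and the Efimov effect for four or more particles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We consider the Schr\"odinger operator of $N$ particles with pair interactions,
\begin{equation}
H=-\sum_{i=1}^N\frac1{2m_i}\Delta_{x_i}+\sum_{i<j}V_{ij}(x_i-x_j),\qquad x_i\in\R^3,\quad m_i>0,
\end{equation}
with the center of mass removed. More precisely, to each cluster $C\subset\{1,\dots,N\}$ we attach the space $X^C=\{(x_i)_{i\in C}:\sum m_ix_i=0\}$, the Euclidean norm $|x|^2=\sum 2m_i|x_i|^2$, and the operator
$$
H_C=-\Delta+\sum_{\alpha\subset C}V_\alpha(x_\alpha)\quad\text{on }L^2(X^C).
$$
Here $\alpha=\{i,j\}$ runs over pairs and $x_\alpha=x_i-x_j$ for $i<j$. Then $H=H_{\{1,\dots,N\}}$.

Efimov \cite{Ef} discovered that three particles can have infinitely many bound states although no two of them bind. The cause is a zero energy resonance in at least two of the pairs. In 1973 Amado and Greenwood \cite{AG} argued that there is no such effect for four or more particles. As a mathematical question, posed by Gridnev \cite{Gr1}, this asks whether the following conditions force the negative spectrum of $H$ to be finite when $N\geq4$.

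\begin{asmp}\label{asmp}
i) Each $V_\alpha$ is real, belongs to $L^2_{loc}(\R^3)$, and satisfies $|x|^2V_\alpha(x)\to0$ as $|x|\to\infty$.\\
ii) $\sigma_{ess}(H)=[0,\infty)$.
\end{asmp}

Part i) is in force throughout. By the HVZ theorem \cite{CFKS}, part ii) says that $H_C\geq0$ for every proper cluster $C$. It allows any number of clusters to be exactly at the point of binding. Our main result answers the question for every $N$.

\begin{theorem}\label{thm:main}
i) If $N=4$ and Assumption~\ref{asmp} holds, then $H$ has finitely many negative eigenvalues.\\
ii) For each $N\geq5$ there is an even $V\in C_c^\infty(\R^3)$ such that, with $m_i=1$ and $V_{ij}=V$, Assumption~\ref{asmp} holds and $H$ has infinitely many negative eigenvalues with permutation symmetric eigenfunctions. For $N=6$ one can take $V$ radial.
\end{theorem}

Both parts come from an analysis of the threshold of each cluster. We say that zero is regular for $H_C$ if $H_C\geq c\la x\ra^{-2}$ for some $c>0$, where $\la x\ra=(1+|x|^2)^{1/2}$. It is a resonance if $H_C\psi=0$ has a positive solution with $\la x\ra^{-1}\psi\in L^2$ and $\psi\notin L^2$. We first show that most obstructions are harmless. This includes all resonances of pairs and triples, and zero eigenvalues of clusters of any size.

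\begin{theorem}\label{thm:finite}
Let $N\geq4$ and let Assumption~\ref{asmp} hold. If zero is not a resonance of $H_C$ for any $C$ with $4\leq|C|\leq N-1$, then $H$ has finitely many negative eigenvalues.
\end{theorem}

For $N=4$ the extra hypothesis is empty, which gives Theorem~\ref{thm:main} i). We then show that the remaining obstruction can produce infinitely many bound states. For identical particles of unit mass we write $H_k$ for the Hamiltonian of $k$ of them.

\begin{theorem}\label{thm:bosons}
Let $N\geq5$, and let $V$ be real, even, bounded and compactly supported. Suppose that Assumption~\ref{asmp} holds for $H_N$, and that zero is regular for $H_k$, $2\leq k\leq N-3$. Then $H_N$ has infinitely many negative eigenvalues if and only if zero is regular for neither $H_{N-2}$ nor $H_{N-1}$. In that case the number $\mathcal N(E)$ of bosonic eigenvalues below $E$ satisfies
\begin{equation}\label{eq:count}
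\liminf_{E\to0^-}\frac{\mathcal N(E)}{\big|\log|E|\big|}\geq\frac{s}{2\pi},
\end{equation}
where $s$ is the positive solution of
\begin{equation}\label{eq:s}
s\cosh(\pi s/2)\sin\gamma\cos\gamma=\sinh(\gamma s)
\end{equation}
with $\gamma=\arcsin\frac1{N-1}$.
\end{theorem}

Regularity for $H_2$ is automatic, see Lemma~\ref{lem:disjoint}. The theorem therefore covers all systems of five bosons with such potentials that satisfy Assumption~\ref{asmp}. The mechanism is Efimov's, with a zero energy bound state of $N-2$ particles acting as one of the three bodies. We do not prove an upper bound matching \eqref{eq:count}. Nor do we treat fermionic sectors, in which the essential spectrum may differ from that of $H$.

The case of three particles is much better understood than that of four or more. Yafaev \cite{Ya} gave the first proof of the effect. Variational proofs are due to Ovchinnikov and Sigal \cite{OS} and to Tamura \cite{Ta}, and Sobolev \cite{So} found the logarithmic counting law. For general $N$, Vugal'ter and Zhislin proved finiteness when the particles split into two groups such that no subsystem meeting both has a virtual level, see \cite[Section II]{Gr1}.

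The closest work is that of Gridnev \cite{Gr1}. For potentials in $L^1\cap L^3$ he proved finiteness when all clusters of at most $N-2$ particles stay nonnegative under a small increase of the attraction. This covers four identical bosons. Barth, Bitter and Vugalter \cite{BBV} gave a variational proof under a hypothesis of the same type. These results exclude resonant pairs, as well as zero eigenvalues of clusters of at most $N-2$ particles. Theorem~\ref{thm:finite} allows both, and by Corollary~\ref{cor:regular} it applies whenever these clusters are regular. Gridnev left the case of $N\geq5$ bosons open. For $N=4$ he conjectured that there are infinitely many bound states when the pair $\{1,2\}$ and the triples $\{1,2,3\}$, $\{1,2,4\}$ are at critical coupling \cite[Conjecture 1]{Gr1}. By Theorem~\ref{thm:main} i), the conclusion fails for every system that meets his hypotheses. An effective field theory calculation of Nishida \cite{Ni} had indicated finiteness for a configuration of this kind. For four particles in the plane see \cite{RS}.

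Our approach is mainly variational. The resolvent expansion in Section~\ref{sec:exp} is adapted from the threshold analysis of Erdo\u{g}an and Green \cite{EG} for the two dimensional Dirac operator, which builds on \cite{JN}. There the symmetric resolvent identity confines the threshold singularity to a term of finite rank. The obstructions are sorted by the decay of the associated solutions, and finiteness of the number of eigenvalues in the gap follows from the expansions. We sort the obstructions similarly for each cluster, by induction on its size. A cluster has no explicit resolvent kernel, so we use a rank one perturbation of $H_C$ as the reference operator, and Hardy inequalities in place of kernel bounds.

The delicate case is a triple that contains a resonant pair. At large distances the pair counts as one dimension instead of three, so the triple behaves like an operator on $\R^4$. Its threshold state just fails to lie in $L^2$, like a p-wave resonance in \cite{EG}; see \cite{Gr2} for this failure and \cite{HS} for the physical picture. We show that the sharp Hardy constant of $\R^4$ is exactly what makes such a state harmless. We also borrow slowly varying conical cut-offs from Vugal'ter and Zhislin \cite{VZ}, and the use of separated scales in a partition of unity from Graf \cite{Graf}.

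We begin in Section~\ref{sec:exp} with the resolvent expansion for a cluster. Section~\ref{sec:three} treats pairs and triples, and Section~\ref{sec:finite} contains the proof of Theorem~\ref{thm:finite}. In Section~\ref{sec:lower} we prove Theorem~\ref{thm:bosons}, and in Section~\ref{sec:ex} we construct the potentials of Theorem~\ref{thm:main} ii). The description of the resonance of $H_{N-1}$, which Section~\ref{sec:lower} uses, is established in Section~\ref{sec:class}.

\section{Resolvent expansions around zero energy}\label{sec:exp}

In this section we fix a cluster $C$ with $|C|\geq2$, and denote the form of $H_C$ by $q$. An operator inequality \emph{on} an open set $\mathcal O$ means the inequality of forms on $H^1_0(\mathcal O)$.

We use three standard facts. For Lipschitz functions with $\sum J_a^2=1$ one has the localization formula \cite{CFKS}
\begin{equation}\label{eq:ims}
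H_C=\sum_aJ_aH_CJ_a-\sum_a|\nabla J_a|^2 .
\end{equation}
If $J$ is Lipschitz with compact support and the real function $\psi\in H^1_{loc}$ solves $H_C\psi=0$, then
\begin{equation}\label{eq:gs}
q(J\psi)=\int|\nabla J|^2\psi^2 .
\end{equation}
Lastly, the potential is in the Kato class. Hence it is infinitesimally form bounded, weak solutions are continuous, and nonnegative solutions obey Harnack's inequality \cite{AS}.

\begin{defin}
Let $H_C\geq0$. A threshold state is a positive solution $\psi\in H^1_{loc}$ of $H_C\psi=0$ with $\la x\ra^{-1}\psi\in L^2$. Zero is a resonance if some threshold state is not in $L^2$. Zero is regular if $H_C\gtrsim\la x\ra^{-2}$.
\end{defin}

If we cut off a threshold state at $|x|\approx R$, its energy tends to zero as $R\to\infty$, by \eqref{eq:gs}. So there is no threshold state in the regular case, and a threshold state in $L^2$ belongs to $\ker H_C$. Our basic hypothesis will be the exterior bound
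\begin{equation}\label{E}
H_C\geq c_0|x|^{-2}\quad\text{on }\{|x|>R_0\},\qquad\text{for some }c_0>0,\ R_0\geq1 .
\end{equation}

\begin{lemma}\label{lem:ext}
Assume \eqref{E}.\\
i) For $0<\eps<c_0$ there are radial functions $J_1,J_2$, depending only on $\eps$ and $R_0$, such that $J_1^2+J_2^2=1$, $J_1$ has compact support, and
\begin{equation}\label{eq:split}
H_C\geq J_1\big(H_C-\eps\la x\ra^{-2}\big)J_1+(c_0-\eps)\la x\ra^{-2}J_2^2 .
\end{equation}
In particular, $H_C$ has finitely many negative eigenvalues.\\
ii) Let $\psi$ be a threshold state. Then for $R\geq R_0$
\begin{equation}\label{eq:tail}
\int_{|x|>2R}\frac{\psi^2}{|x|^2}\les\int_{R<|x|<2R}\frac{\psi^2}{|x|^2}.
\end{equation}
If $c_0>1$, then $\psi\in L^2$.
\end{lemma}

\begin{proof}
Take $J_1=\cos\vartheta$ and $J_2=\sin\vartheta$, where $\vartheta=0$ for $|x|\leq R_0$, and $\vartheta$ then rises to $\pi/2$ linearly in $\log|x|$ with small slope. Now \eqref{eq:ims} gives \eqref{eq:split}. The map $u\mapsto J_1u$ embeds any subspace on which $q$ is negative into a negative subspace of $H_C-\eps\la x\ra^{-2}$ on a fixed ball. That Dirichlet problem has compact resolvent, which proves i).

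Let $J$ be Lipschitz, zero for $|x|\leq R_0$ and constant near infinity. Cutting $J$ off far away and using \eqref{eq:gs}, \eqref{E} and $\la x\ra^{-1}\psi\in L^2$, we get
$$
c_0\int J^2\psi^2|x|^{-2}\leq\int|\nabla J|^2\psi^2.
$$
A cut-off to $|x|>R$ gives \eqref{eq:tail}. The choice $J=\min(|x|,R)$ for $|x|\geq2R_0$ bounds $(c_0-1)\int_{2R_0<|x|<R}\psi^2$ independently of $R$.
\end{proof}

Now let $H_C\geq0$. Fix a nonzero $v\geq0$ in $C_c^\infty(\{|x|<1\})$, and for $\kappa>0$ define
$$
\widetilde H=H_C+\la\cdot,v\ra v,\qquad\psi_\kappa=(\widetilde H+\kappa^2)^{-1}v,\qquad M(\kappa)=1-\la\psi_\kappa,v\ra .
$$
Since $(H_C+\kappa^2)\psi_\kappa=M(\kappa)v$, we have
\begin{equation}\label{eq:M}
0<q(\psi_\kappa)+\kappa^2\|\psi_\kappa\|_2^2=M(\kappa)(1-M(\kappa))\leq M(\kappa).
\end{equation}
The function $M$ is increasing, and the symmetric resolvent identity reads
\begin{equation}\label{eq:res}
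(H_C+\kappa^2)^{-1}=(\widetilde H+\kappa^2)^{-1}+M(\kappa)^{-1}\la\cdot,\psi_\kappa\ra\psi_\kappa .
\end{equation}
The first assertion below is a version of the ground state alternative of Pinchover and Tintarev \cite{PT}.

\begin{lemma}\label{lem:exp}
Assume $H_C\geq0$ and \eqref{E}. Then $\widetilde H\gtrsim\la x\ra^{-2}$. If $M(0+)>0$, zero is regular. If $M(0+)=0$, there is a threshold state $\psi$ with $\la\psi,v\ra=1$. If this state is in $L^2$, then $\psi_\kappa\to\psi$ in $L^2$ as $\kappa\to0$.
\end{lemma}

\begin{proof}
Suppose that $u_k$ is real, $\la x\ra^{-1}u_k$ is bounded in $L^2$, and $q(u_k)\to0$. By \eqref{eq:ims} and $H_C\geq0$, the sequence is bounded in $H^1_{loc}$. Let $\psi$ be the $L^2_{loc}$ limit of a subsequence. The Cauchy-Schwarz inequality for $q$ shows that $H_C\psi=0$. Since $q(|u_k|)=q(u_k)$, also $H_C|\psi|=0$. By Harnack's inequality, either $\psi=0$ or one of $\pm\psi$ is a threshold state.

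If the bound on $\widetilde H$ failed, there would be such a sequence with $\|\la x\ra^{-1}u_k\|_2=1$ and $\la u_k,v\ra\to0$. Its limit is orthogonal to $v$, hence zero. Then \eqref{eq:split} gives $\liminf q(u_k)\geq c_0-\eps$ along the subsequence, a contradiction.

It follows that $\la x\ra^{-1}(\widetilde H+\kappa^2)^{-1}\la x\ra^{-1}$ and $\la x\ra^{-1}\psi_\kappa$ are bounded uniformly in $\kappa$. If $M(0+)>0$, then by \eqref{eq:res} so is $\la x\ra^{-1}(H_C+\kappa^2)^{-1}\la x\ra^{-1}$, and zero is regular. If $M(0+)=0$, then $q(\psi_\kappa)\to0$ by \eqref{eq:M} and $\la\psi_\kappa,v\ra\to1$, so the first paragraph yields $\psi$. If $\psi\in L^2$, then $\widetilde H\psi=v$. Thus $\psi-\psi_\kappa=\kappa^2(\widetilde H+\kappa^2)^{-1}\psi$, which tends to zero because $\ker\widetilde H=\{0\}$.
\end{proof}

The following lemma says that certain obstructions are not felt at distance $R$ and energy of order $R^{-2}$. It is essential that $c$ does not depend on $\eps$.

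\begin{lemma}\label{lem:R}
Assume $H_C\geq0$ and one of the following:\\
i) \eqref{E} holds and zero is not a resonance;\\
ii) for every $c_0<1$, \eqref{E} holds with some $R_0$.\\
Then there is $c>0$ such that for each $\eps>0$ and all $R\geq R(\eps)$,
\begin{equation}\label{R}
H_C+\eps R^{-2}\geq c\,|x|^{-2}\mathbf 1_{|x|>R}.
\end{equation}
\end{lemma}

\begin{proof}
In case i) we may assume that zero is not regular, so $\psi_\kappa\to\psi\neq0$ in $L^2$. Let $\omega=|x|^{-1}\mathbf 1_{|x|>R}$ and $\kappa^2=\eps R^{-2}$. By \eqref{eq:res} and \eqref{eq:M},
$$
\|\omega(H_C+\kappa^2)^{-1}\omega\|\les1+\frac{\|\omega\psi_\kappa\|_2^2}{\kappa^2\|\psi_\kappa\|_2^2}\leq1+\frac{\|\mathbf 1_{|x|>R}\psi_\kappa\|_2^2}{\eps\|\psi_\kappa\|_2^2}.
$$
The last term tends to zero as $R\to\infty$, which gives \eqref{R}.

In case ii), let $0<\delta<\frac12$ and take $R_0$ corresponding to $c_0=1-\delta$. Write $r=|x|$. Choose a Lipschitz function $\eta(r)$ with $\eta=0$ for $r\leq R_0$, $\eta=1$ for $r\geq R_1$, and $0\leq r\eta'\leq\delta$. For $R>R_1$ put
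$$
t=\min(r\eta/R,1),\qquad J_1=\frac{1-t^2}{1+t^2},\qquad J_2=\frac{2t}{1+t^2}.
$$
Since $J_1H_CJ_1\geq0$, \eqref{eq:ims} gives
$$
H_C\geq\frac4{(1+t^2)^2}\Big[(1-\delta)\frac{t^2}{r^2}-(t')^2\Big].
$$
For $r>R$ the right side equals $(1-\delta)r^{-2}$. For $r<R$ it is at least
$$
-4R^{-2}\big[(\eta+r\eta')^2-(1-\delta)\eta^2\big]\geq-16\delta R^{-2}.
$$
Taking $\delta\leq\eps/16$ we obtain \eqref{R} with $c=\frac12$.
\end{proof}

\section{Threshold estimates for pairs and triples}\label{sec:three}

In this section we study pairs with $H_\alpha\geq0$ for which zero is not regular. We call them \emph{resonant}. A pair always satisfies \eqref{E}, by Hardy's inequality in $X^\alpha\cong\R^3$. Hence a resonant pair has a threshold state.

\begin{lemma}\label{lem:pair}
Let $\varphi$ be a threshold state of a pair, and let $\varphi_R$ be the multiple of $\varphi(R\,\cdot)$ with mean one on the unit sphere. Then $\varphi_R\to|x|^{-1}$ as $R\to\infty$, in $C^1_{loc}(\R^3\setminus0)$ and in $L^2_{loc}(\R^3)$. Zero is a resonance, and it is not an eigenvalue.
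\end{lemma}

\begin{proof}
The rescaled potentials tend to zero uniformly away from the origin. By Harnack's inequality and elliptic estimates, $\{\varphi_R\}$ is precompact in $C^1_{loc}(\R^3\setminus0)$ as $R\to\infty$. Each limit is positive and harmonic, so it equals $c_1|x|^{-1}+c_2$ with $c_1+c_2=1$. By \eqref{eq:tail}, $c_2=0$.

Therefore $m(R)=\int_{R<|x|<2R}\varphi^2$ satisfies $m(2R)/m(R)\to2$. This shows that $\varphi\notin L^2$ and that $\int_{|x|<R}\varphi^2\les m(R)$ for large $R$, which gives the convergence in $L^2_{loc}$. A real zero energy eigenfunction would be a multiple of a threshold state, by the first paragraph of the proof of Lemma~\ref{lem:exp}. So there is none.
\end{proof}

\begin{lemma}\label{lem:four}
Let $h$ be the Hamiltonian of a resonant pair, acting in $x\in\R^3$. Let $y\in\R^3$ and $\rho^2=|x|^2+|y|^2$. For each $c<1$ there is $R$ such that $h-\Delta_y\geq c\rho^{-2}$ on $\{\rho>R\}$.
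\end{lemma}

\begin{proof}
Let $b=1+x\cdot\nabla\varphi/\varphi$. Then $b\in L^6_{loc}$ because $\varphi\in H^2_{loc}$, and $b\to0$ at infinity by Lemma~\ref{lem:pair}. As $-\Delta\rho^{-1}=3\rho^{-3}$ in $\R^6$, we have
$$
(h-\Delta_y)\frac\varphi\rho=\frac{1+2b}{\rho^2}\,\frac\varphi\rho .
$$
Since $\varphi/\rho>0$, this implies $h-\Delta_y\geq(1+2b)\rho^{-2}$ on $\{\rho>1\}$.

Given $\eps>0$, choose $r\geq1$ so that $|b|\leq\eps$ for $|x|>r$, and set $b_0=|b|\mathbf 1_{|x|\leq r}$. The operator $b_0^{1/2}(h+1)^{-1/2}$ is compact. Also $\kappa^2(h+1)(h+\kappa^2)^{-1}\to0$ strongly as $\kappa\to0$, because $\ker h=\{0\}$. So $\kappa^2\|b_0^{1/2}(h+\kappa^2)^{-1}b_0^{1/2}\|\leq\eps$ for some $\kappa>0$, that is, $b_0\leq\eps+\eps\kappa^{-2}h$. Let $R\geq\max(2r,1/\kappa)$. On $\{\rho>R\}$, Hardy's inequality in $y$ gives
$$
b_0\rho^{-2}\leq b_0|y|^{-2}\mathbf 1_{|y|>R/2}\leq\eps|y|^{-2}+4\eps h\leq4\eps(h-\Delta_y).
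$$
Thus $(1+8\eps)(h-\Delta_y)\geq(1-2\eps)\rho^{-2}$ there.
\end{proof}

Next consider three bodies labelled $0,1,2$. Their configuration space $\R^6$ has two orthonormal systems of Jacobi coordinates $(z_i,y_i)$, $i=1,2$. Here $z_i$ is a positive multiple of $x_i-x_0$, and $y_i$ is a positive multiple of the position of the remaining body relative to the center of mass of $\{0,i\}$. They are related by the reflection
\begin{equation}\label{eq:refl}
z_2=z_1\sin\gamma+y_1\cos\gamma,\quad y_2=z_1\cos\gamma-y_1\sin\gamma,\qquad\sin^2\gamma=\frac{m_1m_2}{(m_0+m_1)(m_0+m_2)},
\end{equation}
with $0<\gamma<\pi/2$. Equation \eqref{eq:s} has exactly one positive root $s$. Indeed, $\sinh(\gamma s)/(s\cosh(\pi s/2))$ decreases from $\gamma>\sin\gamma\cos\gamma$ to $0$. Let $\rho$ be the radial variable in $\R^6$. The next lemma is Efimov's computation \cite{Ef}, in the form that we need.

\begin{lemma}\label{lem:trial}
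Let $\ell>\pi/s$. There is a real radial $A\in C_c^\infty(\{1<|y|<e^\ell\})$ with the following property. Let $\chi\in C_c^\infty(\R^3)$ be real, radial, equal to one near $0$ and of sufficiently small support, and put
$$
S=\sum_{i=1,2}A(y_i)\frac{\chi(z_i)}{|z_i|}.
$$
Then there is a real $F\in C_c^\infty(\{1<\rho<e^\ell\})$, invariant under \eqref{eq:refl} and vanishing near the three subspaces $\{x_i=x_j\}$, such that
\begin{equation}\label{eq:energy}
\mathcal E:=\int_{\R^6}\big(|\nabla F|^2-(2F+S)\Delta S\big)<0 .
\end{equation}
Here $\Delta S\in L^2$ is computed pointwise on the set $z_1,z_2\neq0$.
\end{lemma}

\begin{proof}
Choose a real $k\in C_c^\infty((0,\ell))$ with $\int((k')^2-s^2k^2)<0$. Let
$$
\Theta=\sum_{i=1,2}\frac{\sinh\big(s\arctan(|y_i|/|z_i|)\big)}{|z_i||y_i|},\qquad G=k(\log\rho)\,\Theta .
$$
The function $\Theta$ is homogeneous of degree $-2$, smooth for $z_1,z_2\neq0$, and square integrable on the unit sphere. For a function $u$ of $r=|z_i|$ and $t=|y_i|$ one has $\Delta(u/rt)=(u_{rr}+u_{tt})/rt$. Polar coordinates in the $(r,t)$ plane then give $\Delta G=\rho^{-2}(k''+s^2k)(\log\rho)\,\Theta$. Hence
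$$
-\int G\Delta G=\|\Theta\|^2_{L^2(\mathbb S^5)}\int\big((k')^2-s^2k^2\big)<0 .
$$
At $z_1=0$ we have $|z_2|=|y_1|\cos\gamma$ and $|y_2|=|y_1|\sin\gamma$. So, as $z_1\to0$,
$$
G=k(\log|y_1|)\Big[\frac{\sinh(\pi s/2)}{|z_1||y_1|}+\frac1{|y_1|^2}\Big(\frac{\sinh(\gamma s)}{\sin\gamma\cos\gamma}-s\cosh\frac{\pi s}2\Big)\Big]+O(|z_1|).
$$
The second term vanishes by \eqref{eq:s}, and the same holds at $z_2=0$. Set $A(y)=\sinh(\pi s/2)k(\log|y|)/|y|$. Then $F_1=G-S$ is Lipschitz, has compact support in $\{1<\rho<e^\ell\}$, and vanishes on $\{z_1=0\}\cup\{z_2=0\}$.

Apply Green's formula on $\{|z_1|,|z_2|>\delta\}$. The boundary terms are $O(\delta)$, so the integral in \eqref{eq:energy}, with $F_1$ in place of $F$, equals $-\int G\Delta G$. This integral is continuous in $F\in H^1$, and subspaces of codimension three have zero capacity. We may therefore approximate $F_1$ by smooth functions that vanish near the three subspaces and their reflections, and then symmetrize.
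\end{proof}

For faster decaying potentials the following is a weak form of the Efimov effect \cite{Ya,Ta}.

\begin{lemma}\label{lem:disjoint}
If two pairs in a triple are resonant, then the Hamiltonian of the triple is not nonnegative.
\end{lemma}

\begin{proof}
Let the pairs be $\{0,1\}$ and $\{0,2\}$, with threshold states $\varphi_1,\varphi_2$. Up to the factor $R^{-2}$, the Hamiltonian is unitarily equivalent to $H^R=-\Delta+R^2\sum V_\alpha(Rx_\alpha)$. Put $S_R=\sum_iA(y_i)\chi(z_i)\varphi_{i,R}(z_i)$. On $\supp F$ all the rescaled potentials tend to zero uniformly. On the support of the $i$th term of $S_R$, all but that of $\{0,i\}$ do. By Lemma~\ref{lem:pair}, $S_R\to S$ and
$$
H^RS_R=-\sum_i\big(\varphi_{i,R}\,\Delta(A\chi)+2A\nabla\chi\cdot\nabla\varphi_{i,R}\big)+o(1)\to-\Delta S
$$
in $L^2$. So the energy of $F+S_R$ tends to $\mathcal E<0$.
\end{proof}

\section{Finiteness of the discrete spectrum}\label{sec:finite}

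In this section we prove Theorem~\ref{thm:finite}. We work in a cluster $D$ with $|D|\geq3$. We assume that all its pairs are nonnegative and that its resonant pairs are mutually disjoint. The other pairs are called \emph{ordinary}. For $C\subset D$ define, with sums over ordinary pairs only,
$$
\cW^C=\sum_{\alpha\subset C}\la x_\alpha\ra^{-2},\qquad\cW^C_R=\sum_{\alpha\subset C}|x_\alpha|^{-2}\mathbf 1_{|x_\alpha|>R}.
$$
We omit the superscript when $C=D$.

For a partition $a$ of $D$ into at least two clusters we write $H_D=H^a+T_a+I_a$. Here $H^a=\sum_{C\in a}H_C$, the operator $T_a$ is the kinetic energy of the relative motion of the clusters, and $I_a$ is the sum of the potentials between different clusters. Hardy's inequality in $\R^3$, applied to the translations of one cluster, gives
\begin{equation}\label{eq:Ta}
T_a\gtrsim|x_\alpha|^{-2}\gtrsim|x|^{-2}\qquad\text{if $\alpha$ joins two clusters of $a$.}
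\end{equation}
A resonant pair has no Hardy inequality with which to absorb localization errors. We therefore need a partition of unity whose cost involves ordinary pairs only.

\begin{lemma}\label{lem:part}
For each large $K$ there are $\theta\in(0,1)$ and locally Lipschitz functions $J_a$ on $X^D\setminus0$, homogeneous of degree zero and indexed by the partitions above, such that $\sum J_a^2=1$ and:\\
i) $\sum|\nabla J_a|^2\les K^{-2}\cW_{\theta|x|}$, with a constant independent of $K$;\\
ii) on $\supp J_a$, every pair joining two clusters of $a$ has $|x_\alpha|\geq\theta|x|$;\\
iii) if a cluster of $a$ contains an ordinary pair, then at each point of $\supp J_a$ some ordinary pair has $|x_\alpha|\leq e^{-K}|x|$.
\end{lemma}

\begin{proof}
Let $p$ be the number of ordinary pairs and $\theta=e^{-4K(p+3)}$. Define $\Lambda(x)\in\R^p$ by
$$
\Lambda_\alpha(x)=\log\max(|x_\alpha|/|x|,\theta).
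$$
For $\xi\in\R^p$, let $j\in\{1,\dots,p+1\}$ be the least index such that no $\xi_\alpha$ lies in $(-4K(j+1),-4Kj)$. Form the graph on $D$ whose edges are the ordinary pairs with $\xi_\alpha\leq-4K(j+1)$. Let $a(\xi)$ consist of its connected components, except that two isolated vertices are joined if they form a resonant pair.

Suppose $\max_\alpha|\xi_\alpha-\Lambda_\alpha(x)|\leq K$, and let $r=e^{-4Kj-3K}|x|$. Then $\theta|x|\leq r\leq e^{-K}|x|$. Edges have $|x_\alpha|\leq r$, and the other ordinary pairs have $|x_\alpha|\geq e^{2K}r$. For large $K$ the graph is not connected. As $|D|\geq3$, it follows that $a(\xi)$ has at least two clusters.

We check ii) and iii) for $a(\xi)$ at the point $x$. Property iii) holds because a cluster that contains an ordinary pair contains an edge. Property ii) is clear for ordinary pairs. If a resonant pair $\{i,i'\}$ joins two clusters, then one of its members, say $i$, has a neighbor $k\neq i'$ in the graph. The pair $\{i',k\}$ is ordinary, since resonant pairs are disjoint, and it is not an edge. Hence $|x_i-x_{i'}|\geq e^{2K}r-r\geq\theta|x|$.

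Let $f_a$ be the indicator of $\{\xi:a(\xi)=a\}$, convolved with a smooth probability density obtained by dilating a fixed one to $[-K,K]^p$. Then $\sum f_a=1$ and $|\nabla f_a|\les K^{-1}$. Put $J_a=f_a(\Lambda)(\sum_bf_b(\Lambda)^2)^{-1/2}$. Properties ii) and iii) follow from the above. Property i) follows from $|\nabla\Lambda_\alpha|\les|x_\alpha|^{-1}\mathbf 1_{|x_\alpha|>\theta|x|}$.
\end{proof}

\begin{defin}
A cluster $C$ is transparent if there is $c>0$ such that $H_C+\eps R^{-2}\geq c\,\cW_R^C$ for each $\eps>0$ and all $R\geq R(\eps)$.
\end{defin}

Single particles and resonant pairs are transparent because the weight is zero. Ordinary pairs are transparent because zero is regular for them. The inductive step is as follows.

\begin{prop}\label{prop:step}
If every proper subcluster of $D$ is transparent, then $H_D$ satisfies \eqref{E}. If moreover $H_D\geq0$ and $H_D$ satisfies \eqref{R}, then $D$ is transparent.
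\end{prop}

\begin{proof}
By the hypothesis and \eqref{eq:Ta}, there is $c_1>0$ such that for all $a$, all $\eps'>0$ and all $r\geq r(\eps')$,
$$
H^a+T_a+\eps'r^{-2}\geq2c_1(\cW_r+|x|^{-2}).
$$
Fix $K$, and with it $\theta$, so that $\sum|\nabla J_a|^2\leq c_1\cW_{\theta|x|}$. For $|x|>R$ this is at most $c_1\cW_{\theta R}$. By Lemma~\ref{lem:part} ii), $|I_a|\leq c_1|x|^{-2}$ on $\supp J_a$ for large $|x|$. We take $r=\theta R$ and $\eps'=\eps\theta^2$, and use \eqref{eq:ims} and $\cW_{\theta R}\geq\cW_R$. For each $\eps>0$ and all $R\geq R(\eps)$ we find
\begin{equation}\label{eq:out}
H_D+\eps R^{-2}\geq c_1(\cW_R+|x|^{-2})\quad\text{on }\{|x|>R\}.
\end{equation}
Given $L>1$, choose $\eps=c_1/(2L^2)$. Then $H_D\geq\frac12c_1|x|^{-2}$ on every shell $\{R<|x|<LR\}$ with $R$ large. There is a radial partition of unity subordinate to such shells with localization error $O((\log L)^{-2}|x|^{-2})$. Taking $L$ large proves \eqref{E}.

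Now let $H_D\geq0$. Apply \eqref{eq:ims} with two radial cut-offs that vary only in $R<|x|<2R$. Drop the inner term and use \eqref{eq:out} for the outer one. With constants $c_2,c_3$ depending only on the masses,
$$
H_D+\eps R^{-2}+c_2|x|^{-2}\mathbf 1_{|x|>R}\geq c_1\mathbf 1_{|x|>2R}\cW_R\geq c_1\cW_{c_3R}.
$$
By \eqref{R}, the left side is at most a fixed multiple of $H_D+\eps R^{-2}$. So $D$ is transparent.
\end{proof}

Under a stronger hypothesis on the subclusters we can identify the constant in \eqref{E} well enough to use Lemma~\ref{lem:R} ii).

\begin{lemma}\label{lem:sharp}
Suppose $H_C\gtrsim\cW^C$ for all $C\subsetneq D$. Then $H_D\gtrsim\cW$ outside a ball. If $D$ contains no resonant pair, \eqref{E} holds for $H_D$ with any $c_0<4$. If $|D|=3$, it holds with any $c_0<1$.
\end{lemma}

\begin{proof}
By \eqref{eq:Ta}, $H^a+T_a\geq c_1\cW$ for all $a$. Since $D$ has an ordinary pair, $|x|^{-2}\les\cW$ for $|x|>1$. Also $\cW_{\theta|x|}\leq2\cW$ for $|x|>1/\theta$. Given $\eps>0$, we choose $K$ and then $R$ large. Then $|I_a|+\sum_b|\nabla J_b|^2\leq\eps c_1\cW$ on $\supp J_a\cap\{|x|>R\}$, and so
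$$
H_D\geq(1-\eps)\sum_aJ_a(H^a+T_a)J_a\quad\text{on }\{|x|>R\}.
$$
This proves the first claim. If a cluster of $a$ contains an ordinary pair, then by Lemma~\ref{lem:part} iii) we have $c_1\cW\geq4|x|^{-2}$ on $\supp J_a\cap\{|x|>R\}$, for $K$ and $R$ large. If $a$ consists of single particles, then $H^a+T_a=-\Delta\geq4|x|^{-2}$, since $\dim X^D\geq6$. In the two cases of the lemma, the only other possibility is a resonant pair together with one particle. Lemma~\ref{lem:four} covers it.
\end{proof}

The absence of resonances in the next statement is known \cite{Gr3,BBV}, for slightly different classes of potentials.

\begin{corollary}\label{cor:regular}
Suppose zero is regular for all $C\subsetneq D$ with $|C|\geq2$. Then $H_C\gtrsim\cW^C$ for these clusters, and every threshold state of $H_D$ is in $L^2$. If zero is also regular for $H_D$, then $H_D\gtrsim\cW$.
\end{corollary}

\begin{proof}
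If $H_C\gtrsim\la x\ra^{-2}$ everywhere and $H_C\gtrsim\cW^C$ outside a ball, then \eqref{eq:ims} gives $\cW^C\les H_C+\la x\ra^{-2}\les H_C$. Both lower bounds now follow from Lemma~\ref{lem:sharp}, by induction on the size of the cluster. The claim about threshold states follows from Lemma~\ref{lem:sharp} and Lemma~\ref{lem:ext} ii).
\end{proof}

\begin{rmk}\label{rmk:unif}
No compactness argument enters Lemma~\ref{lem:R} ii), Proposition~\ref{prop:step}, the lower bounds in Corollary~\ref{cor:regular}, or Lemma~\ref{lem:sharp} in the absence of resonant pairs. For potentials supported in a fixed ball, the constants and radii they produce depend only on that ball, the masses, and the constants and radii in their hypotheses.
\end{rmk}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
As $N\geq4$, all pairs and triples are nonnegative. By Lemma~\ref{lem:disjoint} the resonant pairs are disjoint, so the results of this section apply. Each triple satisfies \eqref{R}, by Lemma~\ref{lem:sharp} and Lemma~\ref{lem:R} ii). It is then transparent by Proposition~\ref{prop:step}.

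Let $4\leq|D|\leq N-1$, and suppose all smaller clusters are transparent. Then $H_D$ satisfies \eqref{E} by Proposition~\ref{prop:step}, and \eqref{R} by Lemma~\ref{lem:R} i). Hence $D$ is transparent. By induction all proper clusters are transparent, so $H$ satisfies \eqref{E}. Lemma~\ref{lem:ext} i) completes the proof.
\end{proof}

\section{Lower bounds on the number of eigenvalues}\label{sec:lower}

In the rest of the paper the particles are identical, with unit mass, and $V$ is even, bounded and compactly supported. We put $n=N-2\geq3$ and write $q_k$ for the form of $H_k$.

\begin{lemma}\label{lem:n+1}
Suppose $H_k\gtrsim\cW$ for $2\leq k<n$, and $H_n\geq0$. Then $H_n$ and $H_{n+1}$ satisfy \eqref{E}, uniformly in the sense of Remark~\ref{rmk:unif}.
\end{lemma}

\begin{proof}
There are no resonant pairs, and clusters of size less than $n$ are transparent. By Lemma~\ref{lem:sharp} and Lemma~\ref{lem:R} ii), $H_n$ satisfies \eqref{E} and \eqref{R}. Now apply Proposition~\ref{prop:step} to $n$ and then to $n+1$ particles.
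\end{proof}

Here and below $\cW$ is summed over all pairs. Assume now that
\begin{equation}\label{eq:crit}
\text{zero is regular for $H_2,\dots,H_{n-1}$;}\qquad\text{$H_n,H_{n+1}\geq0$, and zero is regular for neither.}
\end{equation}
By Corollary~\ref{cor:regular} and Lemmas~\ref{lem:n+1} and \ref{lem:exp}, $H_n$ has a threshold state $\Psi\in L^2$, and $H_{n+1}$ has a threshold state $\Xi$. After averaging, both are permutation symmetric. We normalize $\|\Psi\|_2=1$. If $\eta\in C_c^\infty$ equals one near the origin, \eqref{eq:gs} gives
\begin{equation}\label{eq:cut}
q_n\big(\eta(\cdot/R)\Psi\big)=o(R^{-2}),\qquad R\to\infty .
\end{equation}
For $n+1$ particles and each $j$ we write $x=(w_j,z_j)$. Here $w_j\in\R^{3n-3}$ is the internal configuration of the particles other than $j$. The vector $z_j\in\R^3$ is the position of $j$ relative to their center of mass, scaled so that $|x|^2=|w_j|^2+|z_j|^2$. The following proposition is proved in Section~\ref{sec:class}. It says that $\Xi$ is an s-wave resonance between one particle and the state $\Psi$.

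\begin{prop}\label{prop:Xi}
Assume \eqref{eq:crit}. There are positive multiples $\Xi_R$ of $\Xi$ such that, for every $L>0$,
$$
\int_{|x|<LR}\Big|\Xi_R(x)-\sum_{j=1}^{n+1}\Psi(w_j)\frac R{|z_j|}\Big|^2dx=o(R^3),\qquad R\to\infty .
$$
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:bosons}]
By Corollary~\ref{cor:regular}, zero is not a resonance of $H_n$. If zero is regular for $H_n$, the same corollary shows that it is not a resonance of $H_{n+1}$. This is also true if zero is regular for $H_{n+1}$. In both cases Theorem~\ref{thm:finite} applies. It remains to prove \eqref{eq:count} under \eqref{eq:crit}.

For $N$ particles and each $j$, write $x=(x^j,y^j)$. Here $x^j\in\R^{3n}$ describes the particles other than $j$, and $y^j\in\R^3$ is the scaled position of $j$ relative to them. For $i\neq j$ split $x^j=(w_{ij},z^j_i)$ as above, and let $Y_{ij}=(z_i^j,y^j)\in\R^6$. Then $w_{ij}=w_{ji}$, and $Y_{ij}$, $Y_{ji}$ are related by \eqref{eq:refl} with $m_0=n$ and $m_1=m_2=1$. Thus $\sin\gamma=1/(N-1)$.

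Fix $\ell>\pi/s$, and take $A,\chi,F$ from Lemma~\ref{lem:trial}. In $\R^{3n}$ the subspaces $\{w_i=0\}$ meet only at the origin. So there is a symmetric function $\varrho$, smooth away from $0$ and homogeneous of degree one, with $|x|/2\leq\varrho\leq|x|$ and $\varrho=|z_i|$ in a conic neighborhood of each $\{w_i=0\}$. Let $J=\chi(\varrho)$, where $\chi$ is viewed as a function of the radius. Then $J=\chi(z_i)$ whenever $|w_i|$ is small. Finally let $\eta$ be a radial cut-off as in \eqref{eq:cut}. Our trial function is the symmetric function $u=u_0+u_1$, where
$$
u_0=\sum_{i<j}\eta(w_{ij}/R)\Psi(w_{ij})F(Y_{ij}/R),\qquad u_1=\sum_jG_j\,\Xi_R(x^j),\qquad G_j=A(y^j/R)J(x^j/R).
$$
We take $\supp\chi$ small, and then $\supp\eta$ small. On $\supp G_j$, particle $j$ is at distance $\gtrsim R$ from the others, and these are much closer to one another. On the support of the term $\{i,j\}$ of $u_0$, each of $i$ and $j$ is at distance $\gtrsim R$ from every other particle, and the remaining $n$ are much closer to one another. Hence the terms of each sum have disjoint supports, and for large $R$ the distant particles do not interact. Moreover, $u$ is supported in $\{R<|x|<e^\ell R\}$, and $\|u\|_2^2\les R^6$.

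Let $P=N(N-1)/2$. By \eqref{eq:cut},
$$
q_N(u_0)=PR^4\Big(\int|\nabla F|^2+o(1)\Big).
$$
Near $\supp G_j$ the function $\Xi_R(x^j)$ is annihilated by $H_N$. So \eqref{eq:gs} and Proposition~\ref{prop:Xi} give
\begin{align*}
q_N(u_1)=\sum_j\int|\nabla G_j|^2\,\Xi_R^2&=N(N-1)R^4\Big(\int_{\R^6}\frac{|\nabla(A(y)\chi(z))|^2}{|z|^2}+o(1)\Big)\\
&=PR^4\Big(-\int S\Delta S+o(1)\Big).
\end{align*}
For the cross term, integration by parts gives
$$
q_N(u_0,G_j\Xi_R)=\int\Xi_R\,\big(2\nabla G_j\cdot\nabla u_0+u_0\Delta G_j\big).
$$
Only the terms $\{i,j\}$ of $u_0$, $i\neq j$, meet $\supp G_j$. On the support of such a term, $G_j=(A\chi)(Y_{ij}/R)$ is independent of $w_{ij}$, so no derivative falls on $\eta\Psi$. By Proposition~\ref{prop:Xi}, its contribution is $R^4$ times
$$
\int_{\R^6}\frac{2\nabla(A\chi)\cdot\nabla F+F\Delta(A\chi)}{|z|}+o(1)=-\int_{\R^6}F\,\Delta\frac{A\chi}{|z|}+o(1).
$$
Summing over $i$ and $j$, we get $q_N(u_0,u_1)=PR^4(-\int F\Delta S+o(1))$. Altogether
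$$
q_N(u)=PR^4(\mathcal E+o(1))\leq-cR^{-2}\|u\|_2^2
$$
for all large $R$, with $u\neq0$. The functions with $R=e^{k\ell}$, $k\geq k_0$, have disjoint supports. The min-max principle gives $\mathcal N(E)\geq|\log|E||/(2\ell)-O(1)$. Letting $\ell\downarrow\pi/s$ proves \eqref{eq:count}.
\end{proof}

\section{Construction of the potentials}\label{sec:ex}

In this section we prove the following. Together with Theorem~\ref{thm:bosons} it gives Theorem~\ref{thm:main} ii).

\begin{prop}\label{prop:ex}
For each $n\geq3$ there is an even $V\in C_c^\infty(\R^3)$ for which \eqref{eq:crit} holds. For $n=4$ there is a radial one.
\end{prop}

The potential consists of a well that favors clusters of exactly $n$ particles, a high barrier around the well, and a weak attraction outside. We start with the well. Let $\Omega=-\Omega$ be a compact subset of $\R^3$, and let $U$ be smooth and even. Let $\mathcal K_k$ be the set of configurations of $k$ particles with $x_\alpha\in\Omega$ for all $\alpha$. Define the energy per pair
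$$
e_k=\binom k2^{-1}\inf\Big\{\int|\nabla u|^2+\sum_\alpha U(x_\alpha)|u|^2:\ u\in H^1,\ \|u\|_2=1,\ u=0\text{ a.e. off }\mathcal K_k\Big\},
$$
with $\inf\emptyset=\infty$.

\begin{lemma}\label{lem:well}
For each $n\geq3$ one can choose $\Omega$ and $U$ so that $e_n<e_k$ for $2\leq k\leq n+1$, $k\neq n$. For $n=4$ they can be chosen rotation invariant.
\end{lemma}

\begin{proof}
Let $\nu$ be a unit vector. Let $\Omega$ be the union of the closed balls of radius $\delta$ about the points $4\delta l\nu$, where $l$ is an integer with $1\leq|l|\leq n-1$. Set $U=|x-4\delta l\nu|^2$ on the $l$th ball. For $x\in\mathcal K_k$, let $l_{ij}$ be the index of the ball containing $x_i-x_j$. Then $l_{ij}+l_{jm}+l_{mi}=0$, so $l_{ij}=l_i-l_j$ for distinct integers $l_i$ that differ by at most $n-1$. Hence $\mathcal K_{n+1}=\emptyset$.

For $k\leq n$, the set $\mathcal K_k$ is a finite disjoint union of translates of $\{\max|x_\alpha|\leq\delta\}$. On each of them the potential is a translate of $\sum|x_\alpha|^2=\frac k2|x|^2$. The corresponding oscillator has ground state energy $3(k-1)\sqrt{k/2}$. Therefore $e_k\to3\sqrt{2/k}$ as $\delta\to\infty$, and this limit is strictly decreasing in $k$.

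For the radial example let $\Omega=\{||x|-d|\leq\delta\}$, with $U=(|x|-d)^2$ there. Five points in $\R^3$ cannot be equidistant, so $\mathcal K_5=\emptyset$ when $d/\delta$ is large. Let $k\leq4$. Replacing $u$ by its root mean square over $O(3)$, we may assume that $u$ depends only on the variables $t_\alpha=|x_\alpha|-d\in[-\delta,\delta]$. These are independent coordinates near the regular simplex. The form becomes $\int(\Gamma\nabla u\cdot\nabla u+|t|^2u^2)\mu\,dt$, where $\Gamma_{\alpha\alpha'}=\nabla t_\alpha\cdot\nabla t_{\alpha'}$.

As $d\to\infty$, the normalized density $\mu$ tends to one uniformly. The entries of $\Gamma$ tend to $1$ on the diagonal, to $\frac14$ for pairs that share a particle, and to $0$ otherwise. For $k=2,3,4$ the limit matrix has the eigenvalues
$$
(1),\qquad(\tfrac32,\tfrac34,\tfrac34),\qquad(2,1,1,1,\tfrac12,\tfrac12).
$$
If we next let $\delta\to\infty$, then $e_k$ tends to the mean of their square roots. These means are $1>0.985\ldots>0.971\ldots$.
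\end{proof}

After a dilation, $\Omega\subset\{|x|<\frac13\}$. We may assume that $U$ is supported in the unit ball. Fix $\sigma>0$ with $e_k\geq e_n+2\sigma$ for the values of $k$ in the lemma. Choose smooth, even, nonnegative functions $\phi,\beta,W$, radial if $\Omega$ is, as follows. The function $\phi$ equals one on $\Omega$ and is supported in the unit ball. The set $\{\beta>0\}$ is $\{|x|<1\}\setminus\Omega$. The function $W$ is supported in $\{1<|x|<2\}$, and $\sup_f\int Wf^2/\int|\nabla f|^2=1$. With $W_L=L^{-2}W(\cdot/L)$ and $L\geq1$, put
\begin{equation}\label{eq:V}
V=U-\lambda\phi+B\beta-gW_L,\qquad|\lambda-e_n|\leq\sigma,\quad0\leq g\leq1/n,\quad B>0 .
\end{equation}
Let $\mathcal Q_k$ be the space of $u\in H^1$ that vanish a.e.\ on the set where some $\beta(x_\alpha)>0$. On $\mathcal Q_k$ the form $q_k$ does not depend on $B$.

\begin{lemma}\label{lem:wall}
Let $L$ be large. Then $q_k(u)\gtrsim\|\la x\ra^{-1}u\|_2^2$ on $\mathcal Q_k$, uniformly over each of the following sets of parameters:\\
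i) $2\leq k<n$, with any $\lambda$ and $g$;\\
ii) $k=n$, with a fixed $\lambda<e_n$ and any $g$;\\
iii) $k=n+1$, with $\lambda=e_n$ and $g=0$.\\
If $\lambda=e_n$ and $g=1/n$, then $q_{n+1}$ takes a negative value on $\mathcal Q_{n+1}$.
\end{lemma}

\begin{proof}
Where all $\beta(x_\alpha)$ vanish, each pair has either $x_\alpha\in\Omega$ or $|x_\alpha|\geq1$. The first relation is transitive on distinct particles, since $\frac13+\frac13<1$. It thus defines a partition $a$, possibly with a single cluster, in which case $T_a=0$. The sets belonging to different partitions are a positive distance apart, so we may assume that $u$ lives on one of them. Then
$$
q_k(u)\geq\sum_{C\in a,\,|C|\geq2}\binom{|C|}2(e_{|C|}-\lambda)\|u\|_2^2+\la T_au,u\ra-g\int\sum_\alpha W_L(x_\alpha)|u|^2 .
$$
If $a$ has a cluster of size other than $1$ and $n$, the first term is at least $\sigma\|u\|_2^2$. The last is at most $\frac\sigma2\|u\|_2^2$ in size when $L$ is large.

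If $a$ consists of single particles, then $T_a=-\Delta=\frac2k\sum_\alpha(-\Delta_\alpha)$, where $-\Delta_\alpha$ is the internal kinetic energy of the pair $\alpha$. For $k\leq n$ this gives $g\sum W_L(x_\alpha)\leq\frac12T_a$, and in case iii) we have $g=0$. Hardy's inequality applies.

If $a$ has a cluster of size $n$, the last term vanishes in cases ii) and iii). In case ii) the first term is a positive multiple of $\|u\|_2^2$. In case iii) it is zero, and we use \eqref{eq:Ta}.

For the last claim, choose $f\in C_c^\infty(\R^3\setminus0)$ with $\frac{n+1}{2n}\int|\nabla f|^2<\int Wf^2$. Let $u_*$ be a minimizer for $e_n$, and let $r$ be the position of the last particle relative to the center of mass of the others. For large $L$ the function $u_*f(r/L)$ belongs to $\mathcal Q_{n+1}$. Its energy is
\[
L\Big(\frac{n+1}{2n}\int|\nabla f|^2-\int Wf^2+o(1)\Big)<0.\qedhere
\]
\end{proof}

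\begin{proof}[Proof of Proposition~\ref{prop:ex}]
Fix $L$ as in Lemma~\ref{lem:wall}. The potentials \eqref{eq:V} are supported in a fixed ball and uniformly bounded below. We first explain how to pass to finite barriers.

\emph{Claim.} Let $B_m\to\infty$ and $(\lambda_m,g_m)\to(\lambda,g)$. Suppose that $H_k$ satisfies \eqref{E} uniformly along this sequence, and that $q_k\geq c\la x\ra^{-2}$ on $\mathcal Q_k$ at $(\lambda,g)$. Then $H_k\geq c'\la x\ra^{-2}$ for large $m$, where $c'>0$ depends only on $c$ and $c_0$.

By \eqref{eq:split} with $\eps=\frac14\min(c,c_0)$, it suffices to show that $H_k\geq\frac c2\la x\ra^{-2}$ on a fixed ball for large $m$. If not, then along a subsequence there are $u_m$ supported in the ball with $\|\la x\ra^{-1}u_m\|_2=1$ and $q_k(u_m)\leq c/2$. They are bounded in $H^1$, and $\int\beta(x_\alpha)|u_m|^2\to0$. By Rellich's theorem a weak limit $u$ lies in $\mathcal Q_k$, with $\|\la x\ra^{-1}u\|_2=1$ and $q_k(u)\leq c/2$. This contradiction proves the claim.

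We now show by induction on $k<n$ that $H_k\gtrsim\cW$, uniformly in $\lambda$, $g$ and all large $B$. The bound \eqref{E} is uniform by Hardy's inequality if $k=2$, and by Lemma~\ref{lem:sharp} and Remark~\ref{rmk:unif} if $k\geq3$. The claim and Lemma~\ref{lem:wall} i) give $H_k\gtrsim\la x\ra^{-2}$ uniformly. Corollary~\ref{cor:regular} completes the step. By Lemma~\ref{lem:sharp}, \eqref{E} is then uniform for $H_n$ as well.

Next we tune the depth of the well. For fixed $\lambda<e_n$, the claim and Lemma~\ref{lem:wall} ii) give $H_n\geq0$ for all $g$ when $B$ is large. For $\lambda>e_n$ we have $q_n(u_*)<0$ for all $B$. So for large $B$ there is a largest value $\lambda_B(g)\leq e_n$ of $\lambda$ with $H_n\geq0$, and $\lambda_B(g)\to e_n$ uniformly in $g$. The set of $(\lambda,g)$ with $H_n\geq0$ is closed and convex. Hence $\lambda_B$ is concave and upper semicontinuous on $[0,1/n]$, and therefore continuous. At $\lambda=\lambda_B(g)$ zero is not regular for $H_n$. Otherwise Corollary~\ref{cor:regular} would give $H_n\gtrsim\cW$, and $\lambda$ could be increased.

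Finally we tune $g$, keeping $\lambda=\lambda_B(g)$. By Lemma~\ref{lem:n+1}, $H_{n+1}$ satisfies \eqref{E} uniformly in $g$ and in large $B$. By the claim and Lemma~\ref{lem:wall}, we can fix $B$ so large that $H_{n+1}\geq0$ at $g=0$ but not at $g=1/n$. The potential depends continuously on $g$ in $L^\infty$, so there is a largest $g_*<1/n$ with $H_{n+1}\geq0$. If zero were regular for $H_{n+1}$ at $g_*$, then \eqref{eq:split} with small $\eps$ would give $H_{n+1}\geq0$ for all $g$ near $g_*$. This is impossible, so \eqref{eq:crit} holds at $g=g_*$.
\end{proof}

\section{Structure of the threshold resonance}\label{sec:class}

In this section we prove Proposition~\ref{prop:Xi}. We assume \eqref{eq:crit}, write $(w,z)$ for $(w_{n+1},z_{n+1})$, and set
$$
\tau(R)=\int_{|x|>R}\Xi^2|x|^{-2}\,dx .
$$
There is $\theta_0\in(0,1)$ such that $H_{n+1}=H_n-\Delta_z$ in the region where $|w|\leq\theta_0|z|$ and $|z|$ is large. The first lemma uses the positivity of $\Xi$ to rule out rapid decay.

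\begin{lemma}\label{lem:slow}
The function $R^{3/2}\tau(R)$ is unbounded as $R\to\infty$.
\end{lemma}

\begin{proof}
Let $B_r=\{|w|<r\}$, and let $\hat q$ be the form of $\hat H=H_n+\mathbf 1_{B_1}$. By Lemma~\ref{lem:exp}, $\hat H\gtrsim\la w\ra^{-2}$, so $\hat H$ obeys the maximum principle on balls. For $r>4$, let $\Psi_r\in H^1_0(B_r)$ solve $\hat H\Psi_r=\mathbf 1_{B_1}\Psi$ in $B_r$, and extend it by zero. Since $\hat H\Psi=\mathbf 1_{B_1}\Psi$, we have $0\leq\Psi_r\leq\Psi_{r'}\leq\Psi$ for $r<r'$.

The function $E_r=\Psi-\Psi_r$ minimizes $\hat q$ over $\Psi+H^1_0(B_r)$. Let $\eta$ be supported in $B_1$ and equal to one on $B_{1/2}$. By \eqref{eq:cut},
$$
\int_{B_1}\Psi E_r=\hat q(\Psi,E_r)=\hat q(E_r)\leq\hat q\big((1-\eta(\cdot/r))\Psi\big)=q_n\big(\eta(\cdot/r)\Psi\big)=o(r^{-2}).
$$
As $E_r\geq0$ and $\hat HE_r=0$ in $B_r$, Harnack's inequality gives $\sup_{B_1}E_r=o(r^{-2})$. Therefore, for large $r$,
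$$
H_n\Psi_r=\mathbf 1_{B_1}E_r\leq\mu_r^2\,\Psi_r\quad\text{in }B_r,\qquad\text{with }0<\mu_r=o(1/r).
$$
Take $r=\theta_0R$ and define $p_R(z)=\int\Psi_r(w)\Xi(w,z)\,dw>0$ for $|z|\geq R$. The outward normal derivative of $\Psi_r$ is nonpositive and $\Xi>0$. So Green's formula gives
$$
\Delta p_R=\int\Psi_r\,H_n\Xi\,dw\leq\mu_r^2\,p_R .
$$
Let $y_R(t)$ be $t$ times the mean of $p_R$ over $|z|=t$. Then $y_R>0$ and $y_R''\leq\mu_r^2y_R$ on $[R,\infty)$. The quotient $k=y_R'/y_R$ satisfies $k'\leq\mu_r^2-k^2$. It cannot fall below $-\mu_r$, for it would then reach $-\infty$ at a finite $t$. Thus $y_R(t)\geq(1-o(1))y_R(R)$ for $R\leq t\leq2R$.

Since $\Psi_r$ increases with $r$, we get $y_{2R}(2R)\geq y_R(2R)\geq(1-o(1))y_R(R)$. Hence $y_R(R)\gtrsim R^{-1/8}$ for large dyadic $R$. As $\|\Psi_r\|_2\leq1$, for these $R$
\[
\tau(R)\gtrsim R^{-2}\int_{R<|z|<2R}p_R^2\,dz\gtrsim R^{-2}\int_R^{2R}y_R(t)^2\,dt\gtrsim R^{-5/4}.\qedhere
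\]
\end{proof}

Call $R\geq1$ \emph{admissible} if $r^{3/2}\tau(r)\leq2R^{3/2}\tau(R)$ for $1\leq r\leq R$. By Lemma~\ref{lem:slow} there are arbitrarily large admissible $R$. Put $u_R=\Xi/(R\sqrt{\tau(R)})$. Summing over dyadic shells, we find that as $R\to\infty$ through admissible values,
\begin{equation}\label{eq:mass}
\int_{|x|>R}u_R^2\frac{R^2}{|x|^2}=1,\qquad\int_{|x|<\delta R}u_R^2\les\delta^{1/2}+o(1),\quad0<\delta\leq1 .
\end{equation}
In particular, $u_R$ is bounded in $L^2(|x|<LR)$ for each $L$.

\begin{lemma}\label{lem:limit}
Every sequence of admissible $R\to\infty$ has a subsequence along which, for some $c\geq0$ and all $L>0$,
\begin{equation}\label{eq:limit}
\Big\|u_R-cR^{-1/2}\sum_j\frac{\Psi(w_j)}{|z_j|}\Big\|_{L^2(|x|<LR)}\to0 .
\end{equation}
\end{lemma}

\begin{proof}
We first work near the subspace $\{w=0\}$. Fix $0<\delta<1<L$ and let $\mathcal A=\{\delta<|z|<L\}$. Let $\zeta\in C_c^\infty(\R^3\setminus0)$ equal one on $\mathcal A$. Let $\eta$ be a cut-off as in \eqref{eq:cut}, with $0\leq\eta\leq1$ and with support so small that $|w|<\theta_0|z|$ on $\supp\eta\times\supp\zeta$. Put $v_R=\eta(w/R)\zeta(z/R)u_R$. By \eqref{eq:gs} and \eqref{eq:mass},
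\begin{equation}\label{eq:vR}
\int q_n(v_R(\cdot,z))\,dz+\|\nabla_zv_R\|_2^2\les R^{-2}.
\end{equation}
So $f_R(z)=R^{3/2}\la v_R(\cdot,Rz),\Psi\ra$ is bounded in $H^1$. Along a subsequence it converges in $L^2(\mathcal A)$ to some $f\geq0$. Since $\Psi\in L^2$, the limit does not depend on $\eta$. By a diagonal argument, $f$ is defined on $\R^3\setminus0$.

To identify $f$, let $h\in C_c^\infty(\mathcal A)$, and test the equation $H_{n+1}u_R=0$ against $R^{-3/2}\eta(w/R)\Psi(w)h(z/R)$. This gives
$$
R^{-2}\int\nabla f_R\cdot\nabla h=-R^{-3/2}\int h(z/R)\,q_n\big(u_R(\cdot,z),\eta(\cdot/R)\Psi\big)\,dz .
$$
On the right we may replace $u_R$ by the analogue of $v_R$ with a slightly wider cut-off $\eta$. By the Cauchy-Schwarz inequality for $q_n$, \eqref{eq:vR} and \eqref{eq:cut}, the right side is $o(R^{-2})$. So $f$ is nonnegative and harmonic on $\R^3\setminus0$, that is, $f=c|z|^{-1}+c'$. By \eqref{eq:mass}, $\int_{|z|>1}f^2|z|^{-2}<\infty$. Hence $c'=0$.

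Next we bound the part of $v_R$ orthogonal to $\Psi$. Let $G\in H^1(\R^{3n-3})$ be orthogonal to $\Psi$, and let $\mathcal B=\{|w|<\theta R\}$ for a fixed small $\theta$. Write $G=b\Psi+G_1$ with $\la G_1,v\ra=0$, where $v$ is the function in Lemma~\ref{lem:exp} for $H_n$. That lemma gives $\|\la w\ra^{-1}G_1\|_2^2\les q_n(G_1)=q_n(G)$. From $\la G,\Psi\ra=0$ we get
$$
|b|\,\|\Psi\|^2_{L^2(\mathcal B)}\leq\|G_1\|_{L^2(\mathcal B)}+\|\Psi\|_{L^2(\mathcal B^c)}\|G\|_2 .
$$
Hence $\|G\|_{L^2(\mathcal B)}\les\theta R\,q_n(G)^{1/2}+o(1)\|G\|_2$. We apply this for each $z$ and use \eqref{eq:vR}. The result is
\begin{equation}\label{eq:tube}
\limsup\big\|u_R-cR^{-1/2}\Psi(w)|z|^{-1}\big\|_{L^2(|w|<\theta R,\ z/R\in\mathcal A)}\les\theta,
\end{equation}
with a constant that depends on $\delta$ and $L$. By symmetry the same holds for each $(w_j,z_j)$.

We now work away from $Z=\bigcup_j\{w_j=0\}$. The functions $g_R=R^{3n/2}u_R(R\,\cdot)$ are bounded in $L^2_{loc}(\R^{3n})$. Let $g\geq0$ be a weak limit along a further subsequence. At a point outside $Z$, group the coinciding particles into a partition $a$. All its clusters have fewer than $n$ particles. For $k<n$, Corollary~\ref{cor:regular} gives $H_k\gtrsim\cW\gtrsim\sum|V(x_\alpha)|$, and so $H_k\gtrsim-\Delta$. On the dilate by $R$ of a small neighborhood of the point we thus have $H_{n+1}=H^a+T_a\gtrsim-\Delta$.

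By \eqref{eq:gs}, $g_R$ is then bounded in $H^1_{loc}(Z^c)$, and $g_R\to g$ in $L^2_{loc}(Z^c)$. The limit is harmonic off the subspaces $\{x_\alpha=0\}$. These have zero capacity and $g\in H^1_{loc}(Z^c)$, so $g$ is harmonic on $Z^c$. The subspaces forming $Z$ have codimension at least six. A smooth cut-off at distance $\theta$ from them has first and second derivatives of size $O(\theta)$ in $L^2_{loc}$. As $g\in L^2_{loc}$, it follows that $g$ is harmonic on all of $\R^{3n}$. Being nonnegative, it is constant, and \eqref{eq:mass} forces $g=0$.

To conclude, let $\theta\ll\delta$. The ball $\{|x|<LR\}$ is covered by the ball $\{|x|<2\delta R\}$, the disjoint tubes in \eqref{eq:tube}, and the dilate of a compact subset of $Z^c$. On the small ball both terms in \eqref{eq:limit} have norm $O(\delta^{1/4})+o(1)$. On the last set $u_R$ tends to zero in norm. The $j$th term of the sum contributes $o(1)$ on $\{|w_j|\geq\theta R\}$, because $\Psi\in L^2$. Now let $R\to\infty$, then $\theta\to0$, and then $\delta\to0$.
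\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Xi}]
Along a subsequence as in Lemma~\ref{lem:limit}, we have for $0<t<L$
$$
\frac{\tau(tR)-\tau(LR)}{\tau(R)}\to4\pi(n+1)c^2\Big(\frac1t-\frac1L\Big).
$$
By \eqref{eq:tail}, $\tau(2LR)\les\tau(LR)-\tau(2LR)$, so $\limsup\tau(2LR)/\tau(R)\les c^2/L$. Letting $L\to\infty$ gives $\tau(tR)/\tau(R)\to4\pi(n+1)c^2/t$. The case $t=1$ shows that $4\pi(n+1)c^2=1$.

Thus $c$ is positive and independent of the subsequence. Therefore \eqref{eq:limit} holds as $R\to\infty$ through all admissible values, and $\tau(tR)/\tau(R)\to1/t$. By monotonicity this is uniform for $1\leq t\leq2$, so
$$
(tR)^{3/2}\tau(tR)=\big(t^{1/2}+o(1)\big)R^{3/2}\tau(R).
$$
It follows that $2R$ is admissible whenever $R$ is admissible and large. Hence there is $R_*$ such that every $R_k=2^kR_*$ is admissible. For $R_k\leq R<R_{k+1}$, set $\Xi_R=c^{-1}RR_k^{1/2}u_{R_k}$. The proposition now follows from \eqref{eq:limit}.
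\end{proof}

\end{document}
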